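\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Coro}[theorem]{Corollary}
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{Ques}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rk}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sX}{\mathsf X}
\newcommand{\sH}{\mathsf H}
\newcommand{\sV}{\mathsf V}

\title[On Croke--Kleiner's type theorem]{On Croke--Kleiner's type theorem for geodesic flows of Sasakian $3$-manifolds with short fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

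\begin{abstract}
A theorem of Croke and Kleiner says that a closed Riemannian manifold with a parallel vector field is determined, among all Riemannian manifolds, by the $C^1$ conjugacy class of its geodesic flow. We prove the same for Sasakian $3$-manifolds with short closed fibers over a base of constant or negative curvature. These include the Berger spheres whose Hopf circles are scaled by a factor less than $1/2$. As far as we know, they are the first simply connected manifolds shown to be determined by their geodesic flows. It also follows that every closed orientable $3$-manifold with a fixed point free circle action carries a metric determined by its geodesic flow.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Conjugacy of geodesic flows: nonrigidity and parallel vector fields}
All manifolds below are connected, and all metrics are smooth. For a closed Riemannian manifold $M$, let $\pi:SM\to M$ be the unit tangent bundle and $\varphi^t$ the geodesic flow. A \emph{conjugacy} between the geodesic flows of $M$ and $N$ is a $C^1$ diffeomorphism $F:SM\to SN$ such that
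\[
F\circ\varphi^t=\varphi_N^t\circ F,\qquad t\in\R .
\]
The map $F$ need not send fibers to fibers. The manifold $M$ is called \emph{conjugacy rigid} if every closed Riemannian manifold $N$ admitting such a conjugacy is isometric to $M$.

Round spheres are not conjugacy rigid. They can be deformed through Zoll metrics, and by an observation of Weinstein such a deformation does not change the conjugacy class of the flow (see \cite[Chapter 4]{Besse}). On the other hand, rigidity holds for nonpositively curved surfaces of genus at least two \cite{Croke}, for negatively curved locally symmetric spaces \cite{BCG}, and for round real projective spaces, by the solution of the Blaschke conjecture \cite[Appendix D]{Besse}. A result that needs no assumption on curvature was obtained in 1994.

\begin{theorem}[\cite{CK}]\label{CKthm}
A closed Riemannian manifold with a nonzero parallel vector field is conjugacy rigid.
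\end{theorem}

\subsection{Killing fields in place of parallel fields: the main question}
Croke and Kleiner \cite{CK} ask which closed manifolds are conjugacy rigid. All the examples above have nontrivial fundamental group. Further, Theorem \ref{CKthm} applies to circle bundles with a flat connection, but it says nothing once the horizontal distribution becomes a contact distribution. To our knowledge, the following two basic cases of their question have remained open.

\begin{Ques}\label{question}
\begin{enumerate}
\item Is there a simply connected conjugacy rigid manifold?
\item Does every closed $3$-manifold with a fixed point free circle action of nonzero Euler number carry a conjugacy rigid metric?
\end{enumerate}
\end{Ques}

The closest earlier work on the second part concerns step $2$ nilmanifolds. Eberlein \cite{Eb}, Gordon and Mao \cite{GM}, Gordon, Mao and Schueth \cite{GMS}, and Fana\"{\i} \cite{Fa} proved rigidity results for them. In all these results the second manifold $N$ is assumed to be a nilmanifold as well.

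We answer both parts of Question \ref{question} affirmatively, with no assumption on $N$; see Theorem \ref{mainthm} and its corollaries.

\section{The role of the circle fibration and the main result}

\subsection{Sasakian metrics and their geodesics}
Let $(M,g)$ be a closed Riemannian $3$-manifold with a unit Killing field $Z$ whose flow $Z^t$ has least period $\ell$. Put $\alpha=g(Z,\cdot)$ and $D=\ker\alpha$.

\begin{Def}
We call $M$ \emph{Sasakian of type $(\ell,\theta)$} if there is a constant $\theta>0$ such that $|d\alpha(e_1,e_2)|=\theta$ for every orthonormal basis $e_1,e_2$ of every plane $D_q$. Its fibers are called \emph{short} if $\ell\theta<\pi$.
\end{Def}

The number $\ell\theta$ is invariant under scaling, and the usual normalization in Sasakian geometry is $\theta=2$. We orient $D$ so that
\[
d\alpha=-\theta\mu ,
\]
where $\mu$ is the area form of $D$, extended by $\iota_Z\mu=0$. Rotation by $\pi/2$ makes $D$ a complex line bundle, and we write it as multiplication by $i$.

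The orbit space $B$ is an oriented Riemannian $2$-orbifold. We denote its Gaussian curvature by $K$. If the velocity of a geodesic of $M$ is written as $v+zZ$ with $v\in D$, then $z$ is constant, and the projection of the geodesic to $B$ satisfies
\begin{equation}\label{magnetic}
\nabla_t v=z\theta\, iv .
\end{equation}
Thus, for $v\neq0$, the projection has constant geodesic curvature $z\theta/|v|$. Geodesics with $z=0$ are called \emph{horizontal}.

\begin{example}\label{berger}
Multiply the lengths of the Hopf circles of the unit sphere $S^3\subset\C^2$ by $s>0$, keeping the metric on their orthogonal complements. The resulting \emph{Berger sphere} is Sasakian of type $(2\pi s,2s)$, with $K=4$. Its fibers are short when $s<1/2$, and then its sectional curvature is positive.
\end{example}

\subsection{Short fibers and the main result}

\begin{theorem}\label{mainthm}
Let $M$ be a Sasakian $3$-manifold with short fibers. Assume that the curvature $K$ of its base is either constant or everywhere negative. Then $M$ is conjugacy rigid.
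\end{theorem}

The first stage of the proof needs no assumption on the base. It shows that the geodesic flow detects the Killing field.

\begin{theorem}\label{killingthm}
Let $M$ be Sasakian of type $(\ell,\theta)$ with $\ell\theta<\pi$, and let $F:SM\to SN$ be a conjugacy. Then $N$ is Sasakian of the same type, with a Killing field $Z_N$. Moreover, the map $h=\pi\circ F\circ Z:M\to N$ is a $C^1$ diffeomorphism that intertwines the two circle actions, preserves the transversal orientations, and satisfies $F\circ Z=Z_N\circ h$.
\end{theorem}

\begin{Coro}\label{cor1}
The Berger spheres with $s<1/2$ are conjugacy rigid. So are the round lens spaces $L(p,1)$ with $p\geq5$.
\end{Coro}

This follows from Example \ref{berger} and the fact that the round $L(p,1)$ has type $(2\pi/p,2)$.

\begin{Coro}\label{cor2}
Every closed orientable $3$-manifold with a fixed point free circle action carries a conjugacy rigid metric. In particular, this holds for every spherical space form of dimension $3$.
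\end{Coro}

\begin{proof}
We use standard facts on Seifert fibrations \cite{Scott}. If the Euler number vanishes, there is a closed connection form, hence a metric with a parallel field, and Theorem \ref{CKthm} applies.

Suppose the Euler number is nonzero. If the base orbifold is bad, the manifold is a lens space or $S^3$, and we replace the action by the one induced by the Hopf action. We may therefore give the base a metric of constant curvature. Choose a connection whose curvature is a constant multiple of the area form. This gives a Sasakian metric. Scaling the fibers by $s$ multiplies $\ell\theta$ by $s^2$, so Theorem \ref{mainthm} applies for small $s$.

Finally, every spherical space form is diffeomorphic to $S^3/\Gamma$ with $\Gamma\subset U(2)$, and so it inherits the Hopf action.
\end{proof}

\begin{rk}
Some restriction on $\ell\theta$ is necessary, because the round $S^3$ has $\ell\theta=4\pi$ and is not rigid. We do not know the optimal bound. We also do not treat higher dimensions, merely continuous conjugacies, or rigidity over bases other than those in Theorem \ref{mainthm}.
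\end{rk}

Let us compare the proof with earlier work. Lin and Zelenko \cite{LZ}, building on \cite{JMZ}, study fiber preserving equivalences of sub-Riemannian geodesic flows (see also \cite{SZ}). They convert the equivalence into an infinite linear system, arranged in layers by differentiation along the flow, whose coefficients are polynomial in the momenta. They then recover the geometry from the coefficients of a few simple monomials in the solvability conditions.

We use a system that resembles theirs to identify the base of $N$. A conjugacy does not preserve fibers, so we first need Theorem \ref{killingthm} to have a fibration on $N$ at all. After that, we set up our system for first integrals of \eqref{magnetic}, and a single monomial in the fourth layer forces constant curvature. The geometric content of that coefficient is known. It is the drift of small circles which underlies the theorem of Darboux and Baule \cite{Baule}, and it appears in the normal form of Asselle and Benedetti \cite{AB}.

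Theorem \ref{killingthm} rests on a different ingredient. As in \cite{CK} and in the Berger--Kazdan argument \cite[Appendices D, E]{Besse}, we combine the invariance of volume with an inequality along individual geodesics. Our inequality comes from the maximality of short timelike geodesics in $SL_2(\R)$. This is a classical fact, extended to symplectic groups in \cite{ABP}, and we prove the version we need.

\section{The linearized conjugacy and the layered algebraic system}

From now on $M$ is Sasakian of type $(\ell,\theta)$ with $\ell\theta<\pi$, and $F:SM\to SN$ is a conjugacy. In particular $\dim N=3$. Put
\[
C=\{Z(q):q\in M\}\subset SM,\qquad h=\pi\circ F\circ Z .
\]
For every $q\in M$, the curve $\gamma_q(t)=h(Z^tq)$ is an $\ell$-periodic unit speed geodesic of $N$.

\subsection{The second invariant form}
Let $X$ be the generator of $\varphi^t$, and let $\lambda,\lambda_N$ be the Liouville forms on $SM$ and $SN$. Set $\beta=F^*\lambda_N$, and write $d\beta$ for $F^*d\lambda_N$. Both forms are continuous and invariant under the flow, and
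\[
\beta(X)=\lambda(X)=1,\qquad \iota_Xd\beta=\iota_Xd\lambda=0 .
\]
The next lemma is the volume argument of \cite{CK}.

\begin{Lemma}\label{stokes}
For $(Y,k)=(SM,2)$ and for $(Y,k)=(C,1)$,
\[
\int_Y\beta\wedge(d\beta)^k=\int_Y\lambda\wedge(d\lambda)^k .
\]
In particular, $\vol N=\vol M$, and the volume forms $\beta\wedge(d\beta)^2$ and $\lambda\wedge(d\lambda)^2$ define the same orientation.
\end{Lemma}

\begin{proof}
Put $\kappa=\beta-\lambda$ and $\Omega=\sum_{j=0}^{k-1}(d\beta)^j\wedge(d\lambda)^{k-1-j}$. The difference of the integrands is
\[
\kappa\wedge(d\beta)^k+\lambda\wedge d\kappa\wedge\Omega .
\]
By Stokes' formula, the second term has the same integral as $d\lambda\wedge\kappa\wedge\Omega$. The formula applies here because $F$ is a $C^1$ limit of smooth maps. The top degree forms $\kappa\wedge(d\beta)^k$ and $d\lambda\wedge\kappa\wedge\Omega$ are annihilated by $\iota_X$, and $X$ is a nowhere zero field tangent to $Y$. Hence both forms vanish.
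\end{proof}

Let $E_q=T_{Z(q)}SM/\R X$. An element of $E_q$ is a pair $(\delta x,\delta v)\in D_q\oplus D_q$, consisting of the variations of the point in the base and of the horizontal velocity. Identify the planes $D_{Z^tq}$ with $D_q$ by $dZ^t$. By \eqref{magnetic}, the linearized flow along $C$ is
\[
\delta\dot x=\delta v,\qquad \delta\dot v=i\theta\,\delta v .
\]
In the coordinates $\nu=(i\theta)^{-1}\delta v$ and $y=\delta x-\nu$ it becomes
\begin{equation}\label{linflow}
d\varphi^t(y,\nu)=(y,e^{i\theta t}\nu).
\end{equation}
The tangent space of $C$ corresponds to $\nu=0$. Since $\lambda=\langle v,dx\rangle+z\alpha$ and $dz=0$ at points of $C$, we have on $E_q$
\[
d\lambda(\xi_1,\xi_2)=\langle\delta v_1,\delta x_2\rangle-\langle\delta v_2,\delta x_1\rangle-\theta\mu(\delta x_1,\delta x_2)
=\theta\mu(\nu_1,\nu_2)-\theta\mu(y_1,y_2).
\]

\begin{Lemma}\label{signs}
There are positive continuous $Z$-invariant functions $b_0,b_1$ on $M$ such that, on $E_q$,
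\begin{equation}\label{dbeta}
d\beta(\xi_1,\xi_2)=\theta b_1\,\mu(\nu_1,\nu_2)-\theta b_0\,\mu(y_1,y_2).
\end{equation}
Moreover, $\int_Mb_0\,d\!\vol=\vol M$.
\end{Lemma}

\begin{proof}
The form $d\beta$ is nondegenerate on $E_q$ and invariant under \eqref{linflow}. As $e^{i\theta\ell}\ne1$, invariance under $d\varphi^\ell$ excludes terms that pair $y$ with $\nu$. This gives \eqref{dbeta} with nowhere zero, continuous, invariant functions $b_0,b_1$.

On $C$ we have $\beta\wedge d\beta=b_0\,\lambda\wedge d\lambda$. So Lemma \ref{stokes} gives the integral identity, and therefore $b_0>0$. At points of $C$ we also have $\beta\wedge(d\beta)^2=b_0b_1\,\lambda\wedge(d\lambda)^2$. The last assertion of Lemma \ref{stokes} then gives $b_1>0$.
\end{proof}

\subsection{The Jacobi curve of a closed geodesic of $N$}\label{jacobisec}
Fix $q\in M$, an identification $D_q\cong\C=\R^2$ by an oriented orthonormal basis, and a parallel orthonormal frame of the normal bundle along $\gamma_q:\R\to N$. For $\xi=(y,\nu)\in E_q$, the vector $dF(\xi)$ determines a normal Jacobi field $J_\xi$ along $\gamma_q$. Define smooth real $2\times2$ matrices $U(t),W(t)$ by
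\begin{equation}\label{UW}
J_\xi(t)=\sqrt{\theta b_0(q)}\;U(t)y+\sqrt{\theta b_1(q)}\;W(t)\nu .
\end{equation}
Set
\[
a=\det U,\qquad A=\operatorname{adj}(U)\,W,
\]
where $\operatorname{adj}$ denotes the adjugate matrix. Where $a\ne0$, set also $G=U^{-1}W=A/a$. We split $A$ into its complex linear and antilinear parts, $A\zeta=A_+\zeta+A_-\bar\zeta$, with $A_\pm\in\C$. Below, $i$ also denotes the real matrix of multiplication by $i$.

\begin{Lemma}\label{jacobi}
\begin{enumerate}
\item We have $\det W=a$. Where $a\neq0$,
\[
\det G=1,\qquad \det G'=a^{-2},\qquad U^{T}U=-a^2\,i\,G'G^{-1}.
\]
\item There are smooth functions $\varrho>0$ and $\tau$, and a smooth curve $\mathbf n$ in the unit sphere $S^2\subset\R\times\C$, such that
\[
A_+=\varrho e^{i\tau},\qquad (a,A_-)=\varrho\,\mathbf n .
\]
They satisfy $|\tau'|>|\mathbf n'|$ for all $t$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $d\beta(\xi_1,\xi_2)=\langle J_{\xi_1}',J_{\xi_2}\rangle-\langle J_{\xi_1},J_{\xi_2}'\rangle$. By \eqref{dbeta}, this means
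\begin{equation}\label{wronski}
\mathcal M^{T}\begin{pmatrix}0&-\mathbf 1\\ \mathbf 1&0\end{pmatrix}\mathcal M=\begin{pmatrix}i&0\\0&-i\end{pmatrix},
\qquad \mathcal M=\begin{pmatrix}U&W\\U'&W'\end{pmatrix}.
\end{equation}
Inverting this identity, we obtain
\[
WiW^T=UiU^T,\qquad W'iW^T-U'iU^T=-\mathbf 1 .
\]
For every $2\times2$ matrix $P$ we have $PiP^T=P^TiP=(\det P)\,i$. So the first relation gives $\det W=a$. For $a\ne0$, the second gives $W'W^{-1}-U'U^{-1}=i/a$, that is,
\[
G'G^{-1}=a^{-1}U^{-1}iU .
\]
Together with $U^T=-a\,iU^{-1}i$, this proves (1).

Next, $|A_+|^2-|A_-|^2=\det A=a^2$. Up to sign, $a$ and the entries of $A$ are all the $2\times2$ minors of the matrix $(U\ W)$, which has rank two. Hence $A_+\neq0$, and $\varrho,\tau,\mathbf n$ are well defined.

Where $a\neq0$, we have $A'=a'G+aG'$ and $\tr(G'G^{-1})=0$. It follows that
\begin{equation}\label{timelike}
\det A'-(a')^2=1 .
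\end{equation}
This is a polynomial identity in the entries of $\mathcal M$, and it was derived from \eqref{wronski} and $a\ne0$ alone. The solutions of \eqref{wronski} form a coset of $Sp(4,\R)$, which is a connected analytic manifold, and $a$ does not vanish identically on it. Therefore \eqref{timelike} holds also where $a=0$. Finally,
\[
\det A'-(a')^2=|A_+'|^2-|A_-'|^2-(a')^2=\varrho^2\bigl((\tau')^2-|\mathbf n'|^2\bigr),
\]
which proves (2).
\end{proof}

\subsection{The layered system for first integrals}
Let $O$ be an oriented Riemannian surface of curvature $K$. On its unit tangent bundle, let $\sX$ be the geodesic field, $\sV$ the generator of rotations of the fibers, and $\sH=[\sV,\sX]$. Curves of constant geodesic curvature $1/r$ are the projections of the integral curves of $\sV+r\sX$.

Given a function $f_0=f$ on $O$, a series $\sum r^kf_k$ is a formal first integral of $\sV+r\sX$ exactly when
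\begin{equation}\label{layers}
\sV f_k=-\sX f_{k-1},\qquad k\geq1 .
\end{equation}
We call the $k$th equation the \emph{$k$th layer}. Write a tangent vector of length $r$ as a complex number $v$, and look for $r^kf_k$ among homogeneous polynomials of degree $k$ in $v,\bar v$. The operator $\sV$ multiplies the monomial $v^m\bar v^{\,n}$ by $i(m-n)$. So each layer is a linear algebraic system on the fibers. Its only solvability condition is that the coefficient of $(v\bar v)^{k/2}$ in $r^k\sX f_{k-1}$ vanishes.

Define $\{f,K\}$ by $df\wedge dK=\{f,K\}\,\mu$, where $\mu$ is the area form of $O$. The following is proved in Appendix \ref{app}.

\begin{Prop}\label{layerprop}
For every smooth real function $f$ on $O$, the first three layers have a real solution for which the coefficient of $(v\bar v)^2$ in $r^4\sX f_3$ equals $\frac18\{f,K\}$. Consequently, there are smooth real functions $f_1,\dots,f_4$ on $SO$ such that
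\begin{equation}\label{drift}
(\sV+r\sX)\Bigl(\sum_{k=0}^4r^kf_k\Bigr)=\frac{r^4}{8}\{f,K\}+r^5\,\sX f_4 .
\end{equation}
\end{Prop}

\section{Proof of Theorem \ref{mainthm}}

\subsection{Main steps in the proof of Theorem \ref{mainthm}}
The first two steps concern the matrices of subsection \ref{jacobisec}, for an arbitrary point $q\in M$.

\begin{Prop}\label{step1}
For all $t$ we have $a(t)\neq0$ and
\begin{equation}\label{period}
a(t+\ell)=a(t),\qquad A(t+\ell)=A(t)e^{i\theta\ell},\qquad \tau(t+\ell)=\tau(t)+\theta\ell .
\end{equation}
\end{Prop}

\begin{Prop}\label{step2}
We have $\int_0^\ell|a|\,dt\geq\ell/\theta$. If equality holds, then $|a|=1/\theta$ and $U^TU$ is constant on $[0,\ell]$.
\end{Prop}

Let us deduce Theorem \ref{killingthm} from these two statements.

\begin{proof}[Proof of Theorem \ref{killingthm}]
Write $U_q,a_q$ for the values of $U,a$ at $t=0$. The differential $dh$ sends $Z(q)$ to the unit vector $\gamma_q'(0)$. For $y\in D_q$, the normal component of $dh(y)$ is $\sqrt{\theta b_0}\,U_qy$. So the Jacobian of $h$ has absolute value $\theta b_0|a_q|$, and by Proposition \ref{step1} the map $h$ is a covering. The fibers of $SM$ and $SN$ are $2$-spheres, so $h=\pi\circ F\circ Z$ induces an isomorphism of fundamental groups. Hence $h$ is a $C^1$ diffeomorphism.

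By \eqref{linflow}, $|a(t)|=|a_{Z^tq}|$. Averaging over the circle action and using Proposition \ref{step2} and Lemma \ref{signs}, we get
\[
\vol N=\int_Mb_0(q)\Bigl(\frac\theta\ell\int_0^\ell|a_{Z^tq}|\,dt\Bigr)d\!\vol(q)\ \geq\ \int_Mb_0\,d\!\vol=\vol M .
\]
By Lemma \ref{stokes}, this is an equality. By continuity, equality holds in Proposition \ref{step2} for every $q$.

Let $w\in T_qM$ have $D$-component $y$. Then
\[
|dh(w)|^2=\beta\bigl(dZ(w)\bigr)^2+\theta b_0\,|U_qy|^2 ,
\]
where $Z$ is regarded as a map $M\to SM$. The first term is invariant under $Z^t$ because $\beta$ is invariant under the flow. The second is invariant because $U^TU$ is constant along every orbit. Thus the maps $h\circ Z^t\circ h^{-1}$ are isometries of $N$. By the Myers--Steenrod theorem, they form the flow of a smooth Killing field $Z_N$. This flow has least period $\ell$, and $Z_N\circ h=F\circ Z$, so $Z_N$ has unit length.

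Let $\alpha_N$ be the form dual to $Z_N$. By \eqref{dbeta}, $h^*d\alpha_N=-\theta b_0\mu$. Orient $\ker\alpha_N$ by means of $h$. The pullback of its area form is then $\theta b_0|a_q|\,\mu=b_0\mu$. So $N$ is Sasakian of type $(\ell,\theta)$, and this orientation is the one fixed in Section 2.
\end{proof}

Now $N$ has a base $B_N$, whose curvature we denote by $K_N$. The next step identifies it.

\begin{Prop}\label{step3}
If $K$ is constant, then $K_N$ is equal to the same constant.
\end{Prop}

For the last step, suppose that $K\equiv0$ or $K<0$. Then the universal covers $\widetilde M$ and $\widetilde N$ are principal $\R$-bundles over complete Riemannian planes $\widetilde B$ and $\widetilde B_N$ (see \cite{Scott}; for $N$, use the equivariant map $h$). Identify $\Gamma=\pi_1M$ with $\pi_1N$ by $h$, and let $\overline\Gamma$ be the quotient of $\Gamma$ by the class of a regular fiber. Choose lifts $\tilde h,\widetilde F$ with $\widetilde F\circ Z=Z_N\circ\tilde h$. Let $\psi:\widetilde B\to\widetilde B_N$ be the $\overline\Gamma$-equivariant map induced by $\tilde h$.

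\begin{Prop}\label{step4}
If $K\equiv0$ or $K<0$, then $F$ maps horizontal geodesics to horizontal geodesics. Moreover, there is a $\overline\Gamma$-equivariant, orientation preserving isometry $\chi:\widetilde B\to\widetilde B_N$ at bounded distance from $\psi$.
\end{Prop}

These four propositions are proved in subsections \ref{sec1}--\ref{sec4}. In subsection \ref{sec5} we assemble the isometry between $M$ and $N$.

\subsection{Proof of Proposition \ref{step1}}\label{sec1}
The values of $a$ and $A$ at $t=0$ define a number $a_q$ and an endomorphism $A_q$ of $D_q$. They depend on the normal frame only through a common sign, and up to this sign they are continuous in $q$. The complex linear part $A_{q,+}$ of $A_q$ is a nonzero complex number, independent of the basis of $D_q$. Hence we have a continuous map
\[
\Theta:M\to S^1,\qquad \Theta(q)=A_{q,+}^2/|A_{q,+}|^2 .
\]

We claim that $\Theta$ has degree zero on each loop $t\mapsto Z^tq$, $0\le t\le\ell$. These loops are all homotopic. For any closed $1$-form $\omega$ on $M$,
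\[
\int_M\omega(Z)\,\alpha\wedge\mu=\int_M\omega\wedge\mu=-\frac1\theta\int_M\omega\wedge d\alpha=0 .
\]
So the common period of $\omega$ over these loops is zero. The loops are therefore trivial in real homology, and the claim follows.

By \eqref{linflow}, \eqref{UW} and the invariance of $b_0,b_1$,
\begin{equation}\label{equivariance}
\bigl(a(t),A(t)\bigr)=\pm\bigl(a_{Z^tq},\,A_{Z^tq}\,e^{i\theta t}\bigr).
\end{equation}
Thus $2(\tau(t)-\theta t)$ is a continuous argument of $\Theta(Z^tq)$, and by the claim it is $\ell$-periodic. This is the third relation in \eqref{period}. By \eqref{equivariance}, the first two relations hold up to a common sign, and the third shows that the sign is positive.

By Lemma \ref{jacobi}(2), $\tau'$ never vanishes. In view of \eqref{period}, we get
\begin{equation}\label{causal}
\tau'>|\mathbf n'| .
\end{equation}
Suppose that $a(t_0)=0$. Then $\mathbf n(t_0)$ lies on the equator $S^2\cap(\{0\}\times\C)$. By \eqref{period}, the point $\mathbf n(t_0+\ell)$ is obtained from it by rotating the equator through the angle $-\theta\ell$. As $\theta\ell<\pi$, the spherical distance between these two points is $\theta\ell$. But by \eqref{causal} and \eqref{period}, the curve $\mathbf n$ joins them with length less than $\theta\ell$. This contradiction proves the proposition. \qed

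\subsection{Proof of Proposition \ref{step2}}\label{sec2}
We may choose the normal frame so that $a>0$. Replacing $U$ by $UP$, with a constant $P\in SL_2(\R)$, preserves \eqref{wronski} and $a$, and it replaces $A$ by $P^{-1}A$. The first two relations in \eqref{period} are preserved. So is the third, since $\tau(t+\ell)-\tau(t)$ is congruent to $\theta\ell$ modulo $2\pi$ and depends continuously on $P$ in a connected group. Hence \eqref{causal} is preserved too. The assertion to be proved is unaffected by this replacement.

Taking $P=G(0)$, we may therefore assume that
\[
G(0)=\mathbf 1,\qquad G(\ell)=e^{i\theta\ell},\qquad \tau(0)=0,\qquad \tau(\ell)=\theta\ell .
\]
Then $\mathbf n(0)=\mathbf n(\ell)=(1,0)$. Let $d(t)$ be the spherical distance from $\mathbf n(t)$ to $(1,0)$, so that $\cos d=a/\varrho>0$. For $0<t<\ell$, inequality \eqref{causal} gives
\[
d<\tau,\qquad d<\theta\ell-\tau<\pi-\tau .
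\]
Hence $|\cos\tau|<\cos d$, and
\[
\tfrac12\tr G=\frac{\operatorname{Re}A_+}{a}=\frac{\cos\tau}{\cos d}\in(-1,1).
\]
Put $s=\arccos(\frac12\tr G)$. This function is continuous on $[0,\ell]$ and smooth on $(0,\ell)$, with $s(0)=0$ and $s(\ell)=\theta\ell$. On $(0,\ell)$ we can write
\[
G=\cos s\cdot\mathbf 1+\sin s\cdot R,\qquad \tr R=0,\quad \det R=1 .
\]

The determinant is a quadratic form of signature $(2,2)$ on $2\times2$ matrices. For this form, $\mathbf 1$ and $R$ are orthogonal vectors of square $+1$, and $R'$ is orthogonal to both. So $\det R'\le0$, with equality only if $R'=0$. By Lemma \ref{jacobi}(1),
\[
a^{-2}=\det G'=(s')^2+\sin^2s\,\det R'\le(s')^2 .
\]
Thus $s'$ does not vanish. It is therefore positive, and
\[
\int_0^\ell\frac{dt}{a}\le s(\ell)-s(0)=\theta\ell .
\]
The Cauchy--Schwarz inequality now gives $\int_0^\ell a\,dt\geq\ell/\theta$.

In the case of equality, $a=1/\theta$, $s'=\theta$ and $R'=0$. Then $G'G^{-1}=\theta R$ is constant, and so is $U^TU$, by Lemma \ref{jacobi}(1). \qed

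\subsection{Proof of Proposition \ref{step3}}\label{sec3}
Suppose that $dK_N\neq0$ at a regular point $b$ of $B_N$. Choose a smooth function $f$ near $b$ and a small disc $O\ni b$ such that $\{f,K_N\}>0$ on $\overline O$. For all sufficiently small $r>0$, the right-hand side of \eqref{drift} has a positive lower bound over $\overline O$, while the function being differentiated is bounded there. So no curve of sufficiently large constant geodesic curvature stays in $O$ for all time.

Let $c_N\subset SN$ be the closed orbit formed by the vectors $Z_N$ over $b$. By \eqref{magnetic} and the previous paragraph, $c_N$ has a neighborhood in which every complete orbit of the geodesic flow lies in $Z_N(N)$.

By Theorem \ref{killingthm}, $F(C)=Z_N(N)$. Hence the closed orbit $c=F^{-1}(c_N)$ has a neighborhood in which every complete orbit lies in $C$. This is false. Since $K$ is constant, curves of large constant geodesic curvature in $B$ are small circles. So orbits starting close to $c$, with $v\neq0$, stay close to $c$ forever.

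Regular points are dense, so $K_N$ is constant. By the Gauss--Bonnet formula, $\int_MK\,d\!\vol$ equals $2\pi\ell$ times the orbifold Euler characteristic of $B$, and likewise for $N$. The circle actions are conjugate by $h$, and $\vol M=\vol N$. Hence $K_N=K$. \qed

\subsection{Proof of Proposition \ref{step4}}\label{sec4}
For $u\in S\widetilde M$, let $x(u)\in\widetilde B$ and $x_N(u)\in\widetilde B_N$ be the projections of $u$ and of $\widetilde F(u)$. By equivariance and compactness, $x_N(u)$ stays within a bounded distance of $\psi(x(u))$, and $\psi$ is bi-Lipschitz.

Lift a minimizing geodesic of either plane horizontally, apply $\widetilde F$ or $\widetilde F^{-1}$, and project to the other plane. The conjugacy preserves time and the projection does not increase length. So there is a constant $c_0$ such that
\begin{equation}\label{rough}
\bigl|d_{\widetilde B_N}(\psi x,\psi x')-d_{\widetilde B}(x,x')\bigr|\le c_0,\qquad x,x'\in\widetilde B .
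\end{equation}

Let $\Sigma\subset SM$ and $\Sigma_N\subset SN$ be the sets of horizontal unit vectors. For $t\ge0$, the formula
\[
\delta_t(u)=t-d_{\widetilde B_N}\bigl(x_N(u),x_N(\varphi^tu)\bigr)
\]
defines a nonnegative continuous function on $\Sigma$. All geodesics of $\widetilde B$ are minimizing, so by \eqref{rough} these functions are bounded uniformly in $t$. The triangle inequality gives
\[
\delta_{t+t'}\geq\delta_t+\delta_{t'}\circ\varphi^t .
\]
The flow on $\Sigma$ preserves the product of the volume of $M$ and the angular measure. Integrating against this measure, we find that $k\int\delta_t\le\int\delta_{kt}$ is bounded in $k$. Hence $\delta_t\equiv0$.

Thus the image of a horizontal geodesic projects to a unit speed minimizing line, and in particular it is horizontal. So $F(\Sigma)\subset\Sigma_N$. Both sets are closed connected $4$-manifolds, and invariance of domain gives $F(\Sigma)=\Sigma_N$. Consequently, all geodesics of $\widetilde B_N$ are minimizing, and $\widetilde B_N$ has no conjugate points.

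If $K\equiv0$, both planes are Euclidean by Proposition \ref{step3}. Bieberbach's theorem gives an equivariant affine map $\chi$, which lies at bounded distance from $\psi$. It is an isometry by \eqref{rough}.

If $K<0$, we use the theorem of Croke, Fathi and Feldman \cite{CFF}:
\begin{quote}
If two metrics on a closed surface have the same marked length spectrum, one has nonpositive curvature, and the other has no conjugate points, then they are isometric by a map homotopic to the identity.
\end{quote}
Take a torsion free subgroup of finite index in $\overline\Gamma$, and consider the two quotient surfaces. In the absence of conjugate points, the length of a closed geodesic in the class of $\sigma$ is $\lim_{k\to\infty}d(x,\sigma^kx)/k$. By \eqref{rough}, the two surfaces have the same marked length spectrum. We obtain an isometry $\chi:\widetilde B\to\widetilde B_N$ at bounded distance from $\psi$. For every $\sigma\in\overline\Gamma$, the isometry $\chi^{-1}\sigma^{-1}\chi\sigma$ of $\widetilde B$ has bounded displacement, so it is the identity. Thus $\chi$ is equivariant.

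In both cases $\chi$ descends to a map of closed surfaces homotopic to the one induced by $\psi$. So it preserves orientation. \qed

\subsection{Completing the proof of Theorem \ref{mainthm} by comparing the deck groups}\label{sec5}
For $\sigma\in\Gamma$, let $\sigma$ and $\sigma_N$ denote the corresponding deck transformations of $\widetilde M$ and $\widetilde N$. We must find an isometry $\widetilde M\to\widetilde N$ that conjugates one action to the other.

\medskip
\noindent\textbf{Case 1: $K$ is a positive constant.}
By Theorem \ref{killingthm} and Proposition \ref{step3}, the two manifolds have the same $\theta$ and $K$. So both universal covers are the same scaled Berger sphere $S^3\subset\C^2$, with the Killing fields generating the Hopf action. The deck transformations preserve this field, so they lie in $U(2)$.

The lift $\tilde h$ commutes with multiplication by unit scalars and satisfies $\tilde h\sigma=\sigma_N\tilde h$. It induces an orientation preserving $C^1$ diffeomorphism of $\C P^1$. Let $\sigma$ have eigenvalues $\lambda_1,\lambda_2$, and let $e$ be a unit eigenvector for $\lambda_1$. Then $\tilde h(e)$ is an eigenvector of $\sigma_N$ with eigenvalue $\lambda_1$.

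The map $\sigma$ rotates the tangent plane of $\C P^1$ at $[e]$ by $\lambda_2/\lambda_1$. The rotation induced by $\sigma_N$ at $[\tilde h(e)]$ is conjugate to this one by an orientation preserving linear map, so it is the same rotation. Hence $\sigma_N$ also has eigenvalues $\lambda_1,\lambda_2$. The two unitary representations of the finite group $\Gamma$ thus have the same character. They are therefore conjugate in $U(2)$, which acts by isometries.

\medskip
In the remaining cases, the isometry $\chi$ of Proposition \ref{step4} matches the curvature forms of two principal $\R$-connections over planes. It therefore lifts to an isometry $\widetilde M\to\widetilde N$ sending $Z$ to $Z_N$, and we identify the two spaces by this lift. The maps $\sigma$ and $\sigma_N$ preserve $Z$ and $\alpha$ and induce the same map of $\widetilde B$. Hence
\[
\sigma_N=Z^{\epsilon(\sigma)}\circ\sigma
\]
for a homomorphism $\epsilon:\Gamma\to\R$. The class of the fiber acts as $Z^\ell$ in both actions, so $\epsilon$ factors through $\overline\Gamma$.

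\medskip
\noindent\textbf{Case 2: $K\equiv0$.}
If $\overline\Gamma$ contains a nontrivial rotation, its abelianization is finite and $\epsilon=0$. Otherwise $\overline\Gamma$ is a lattice of translations of the plane, and $\widetilde M$ is the Heisenberg group. Conjugating $\sigma$ by an isometric lift of the translation by a vector $\xi$ composes it with the flow of $Z$ for the time $\pm\theta\mu(\xi,\sigma)$, with a fixed sign. Since $\mu$ is nondegenerate, a suitable $\xi$ produces the homomorphism $\epsilon$. So the two actions are conjugate by an isometry.

\medskip
\noindent\textbf{Case 3: $K<0$.}
Every element of $\overline\Gamma$ has finite order or translates an axis in $\widetilde B$. The homomorphism $\epsilon$ vanishes on elements of finite order. Let $\sigma\in\Gamma$ translate an axis by the distance $L$, and let $u$ be a horizontal unit vector over this axis, pointing in the direction of translation. Let isometries act on vectors by their differentials. Then
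\[
\sigma u=Z^w\varphi^Lu
\]
for some $w\in\R$.

By Proposition \ref{step4}, the geodesic of $u_N=\widetilde F(u)$ is horizontal. Its projection stays at bounded distance from the axis, so it is the axis, with the same direction. Thus $u_N=Z^{w'}\varphi^{t'}u$ for some $w',t'$, and
\[
\sigma_Nu_N=Z^{w+\epsilon(\sigma)}\varphi^Lu_N .
\]
For every integer $k$ it follows that
\[
\widetilde F(Z^{kw}u)=\widetilde F(\varphi^{-kL}\sigma^ku)=\varphi^{-kL}\sigma_N^ku_N=Z^{kw+k\epsilon(\sigma)}u_N .
\]
The map $\widetilde F$ commutes with the deck transformation $Z^\ell$. So the curve $t\mapsto Z^{-t}\widetilde F(Z^tu)$ is periodic, and hence bounded. Therefore the sequence $Z^{k\epsilon(\sigma)}u_N$ is bounded, which forces $\epsilon(\sigma)=0$. The two actions of $\Gamma$ coincide.

\medskip
In all three cases $N$ is isometric to $M$, and Theorem \ref{mainthm} is proved. \qed

\appendix
\section{Proof of Proposition \ref{layerprop}}\label{app}
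The structure equations of $SO$ are
\[
[\sV,\sX]=\sH,\qquad [\sV,\sH]=-\sX,\qquad [\sX,\sH]=K\sV .
\]
Following Guillemin and Kazhdan \cite{GK}, put $\eta_\pm=\frac12(\sX\mp i\sH)$, and let $\Omega_k$ be the space of functions $\phi$ with $\sV\phi=ik\phi$. Then $\sX=\eta_++\eta_-$, the operator $\eta_\pm$ maps $\Omega_k$ to $\Omega_{k\pm1}$, and
\begin{equation}\label{comm}
\eta_-\eta_+-\eta_+\eta_-=\tfrac k2K\quad\text{on }\Omega_k .
\end{equation}

Let $f\in\Omega_0$ be real. The first layer of \eqref{layers} is solved by
\[
f_1=i\eta_+f-i\eta_-f .
\]
By \eqref{comm} with $k=0$, we have $\sX f_1=i\eta_+^2f-i\eta_-^2f$. So the second layer is solved by
\[
f_2=-\tfrac12\bigl(\eta_+^2f+\eta_-^2f\bigr).
\]
The function $\sX f_2$ has components only in $\Omega_{\pm1}$ and $\Omega_{\pm3}$, and the third layer is solved by
\[
f_3=-\tfrac i6\eta_+^3f-\tfrac i2\eta_-\eta_+^2f+\tfrac i2\eta_+\eta_-^2f+\tfrac i6\eta_-^3f .
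\]
All three functions are real.

The coefficient of $(v\bar v)^2$ in $r^4\sX f_3$ is the $\Omega_0$-component of $\sX f_3$, which is
\[
-\tfrac i2\bigl(\eta_-^2\eta_+^2f-\eta_+^2\eta_-^2f\bigr).
\]
Let $\Delta_0$ denote the operator $\eta_-\eta_+=\eta_+\eta_-$ on $\Omega_0$. Applying \eqref{comm} with $k=\pm1$ gives
\[
\eta_-^2\eta_+^2f=\Delta_0^2f+\tfrac12\eta_-(K\eta_+f),\qquad
\eta_+^2\eta_-^2f=\Delta_0^2f+\tfrac12\eta_+(K\eta_-f).
\]
So the coefficient equals
\[
-\tfrac i4\bigl(\eta_-K\cdot\eta_+f-\eta_+K\cdot\eta_-f\bigr)
=\tfrac18\bigl(\sX f\cdot\sH K-\sH f\cdot\sX K\bigr)=\tfrac18\{f,K\}.
\]
The real function $\frac18\{f,K\}-\sX f_3$ therefore has zero mean on every fiber, and so it equals $\sV f_4$ for some smooth real $f_4$. This gives \eqref{drift}. \qed

\end{document}
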